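\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,tikz,hyperref}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\dAR}{\dim_{\rm AR}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{example}[equation]{Example}

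\title[Hyperbolic groups and the combinatorial Loewner property]{On Boundaries of Hyperbolic Groups and the Combinatorial Loewner Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kleiner conjectured that if the boundary of a hyperbolic group has the combinatorial Loewner property, then it is quasisymmetric to a Loewner space. The companion conjecture for self-similar spaces was disproved by Anttila and Eriksson-Bique. We disprove the conjecture for groups. In every positive topological dimension, there are infinitely many quasi-isometry classes of hyperbolic groups whose boundaries are combinatorially Loewner and do not attain their Ahlfors regular conformal dimension.

The groups are graph products of finite groups, and they can be taken to be right-angled Coxeter groups. The simplest ones are defined by subdividing the complete graph on four vertices. Their boundaries are Menger curves, and their conformal dimensions are dense in $(1,\infty)$.
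\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Kleiner conjectured that a space with the combinatorial Loewner property is quasisymmetric to a Loewner space, provided that it is self-similar or is the boundary of a hyperbolic group \cite[Conjecture 7.5]{Kl}. Anttila and Eriksson-Bique \cite{AEB} found self-similar counterexamples and left the case of groups open. We show that the conjecture fails for groups as well. Our smallest example is built from the graph in Figure \ref{fig}. The terminology is recalled in Section \ref{sec:core}.

\begin{figure}[ht]
\begin{tikzpicture}[scale=.85]
\draw (-2.4,0)--(2.4,0)--(0,3.4)--(-2.4,0)--(0,1.1)--(2.4,0);
\draw (0,1.1)--(0,3.4);
\foreach \p in {(-2.4,0),(2.4,0),(0,3.4),(0,1.1),(0,0),(0,2.25),(-1.2,1.7),(1.2,1.7),(-1.2,.55),(1.2,.55)}
\node at \p [circle,fill,inner sep=1.3pt]{};
\node at (.25,2.25) {$s$};
\node at (0,-.35) {$t$};
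\node at (-2.4,-.35) {$t_1$};
\node at (2.4,-.35) {$t_2$};
\end{tikzpicture}
\caption{The graph $\Gamma_1$. The reflection in the vertical axis fixes $s$ and its neighbors, and interchanges the two neighbors of $t$.}
\label{fig}
\end{figure}

\subsection{Main theorem}
Loewner spaces, introduced by Heinonen and Koskela \cite{HK}, carry a full theory of quasiconformal maps. A Loewner metric on the boundary of a hyperbolic group is therefore a strong tool for rigidity problems. Such metrics are known for rank one symmetric spaces and for Fuchsian buildings \cite{BP}. The combinatorial Loewner property (CLP) is a discrete, quasisymmetrically invariant consequence of the Loewner property. It was verified for many Coxeter groups by Bourdon and Kleiner \cite{BourK}, and for some right-angled buildings by Clais \cite{Clais}. The following conjecture would have made all of these boundaries Loewner.

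\begin{conjecture}[Kleiner]\label{conj}
If the boundary of a hyperbolic group satisfies the CLP, then it is quasisymmetric to a Loewner space.
\end{conjecture}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every integer $n\ge1$ there are hyperbolic right-angled Coxeter groups $G$, in infinitely many quasi-isometry classes, such that $\partial G$ has topological dimension $n$, satisfies the CLP, and does not attain its Ahlfors regular conformal dimension. In particular, $\partial G$ is not quasisymmetric to a Loewner space.
\end{theorem}

Boundaries of hyperbolic groups are approximately self-similar, so this contains the main theorem of \cite{AEB}. In dimension one the examples are explicit, and their conformal dimensions can be placed in any subinterval of $(1,\infty)$. Let $\Gamma_\ell$ be the complete graph on four vertices with every edge subdivided into $2\ell$ edges.

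\begin{theorem}\label{thm:explicit}
Let $\ell\ge1$ and $q\ge2$, and let $G$ be the graph product over $\Gamma_\ell$ of groups of order $q+1$. Then $G$ is hyperbolic, and $\partial G$ is a Menger curve which satisfies the CLP and does not attain its Ahlfors regular conformal dimension $Q(\ell,q)$. The numbers $Q(\ell,q)$ are dense in $(1,\infty)$.
\end{theorem}

For $\ell=1$ and vertex groups $(\mathbb Z/2)^2$, this is a right-angled Coxeter group with twenty generators.

\subsection{Background}
The counterexamples of \cite{AEB} are Laakso-type fractals with a \emph{removable edge}, that is, an edge which the extremal weight for modulus does not see. Attainment for symmetric spaces of this type was studied further in \cite{AER}. David and Eriksson-Bique \cite{DEB} related Kleiner's conjecture for a two-dimensional fractal to analytically one-dimensional planes. More recently, non-attainment was proved for products of Sierpi\'nski carpets \cite{AEBprod}, and then for the standard carpet itself by Chen, Jiao and Qiu \cite{CJQ} and by Wang, Wen and Zhou \cite{WWZ}. These works concern self-similar fractals, and we know of no earlier counterexample to Conjecture \ref{conj}.

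Our method does not apply to group boundaries that are carpets or spheres. For the $2$-sphere, Conjecture \ref{conj} follows from Cannon's conjecture, a proof of which has been announced in \cite{OAI}.

We use several earlier ideas. That symmetry can make a piece of a space removable, and that porosity then prevents attainment, is the idea of \cite{AEB}. Averaging over a compact symmetry group is used in \cite{DEB}. Our proof of the CLP follows the strategy of \cite{BourK}: curves are reflected in walls, and curves near parabolic limit sets of small conformal dimension are discarded. Automorphisms that act on one side of a wall by a symmetry of the defining graph go back to Haglund and Paulin \cite{HP}. The new point is that these automorphisms can produce both the CLP and the removable pieces, in a single group.

Graph products and our examples are described in Section \ref{sec:gp}, and their conformal dimensions are estimated in Section \ref{sec:dim}. Section \ref{sec:clp} establishes the CLP. Section \ref{sec:main} proves non-attainment and the two theorems.

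\section{Core concepts}\label{sec:core}

\subsection{Conformal dimension}
A compact metric space is \emph{Ahlfors $p$-regular} if it carries a measure $\mu$ with $\mu(B(x,r))\asymp r^p$ for all $r$ up to the diameter. The \emph{gauge} of $(Y,d)$ consists of the metrics $d'$ for which the identity $(Y,d)\to(Y,d')$ is quasisymmetric. The \emph{conformal dimension} $\dAR Y$ is the infimum of the $p$ for which the gauge contains a $p$-regular metric. It is \emph{attained} if the infimum is a minimum. Finite sets are given dimension $0$. Among uniformly perfect doubling compacta, $\dAR$ is monotone under inclusion \cite[Chapter 14]{He}. A \emph{Loewner space} is a compact Ahlfors $Q$-regular $Q$-Loewner space with $Q>1$. We only need that such a space attains its conformal dimension \cite{Ty}.

Let $d'$ be a $p$-regular metric in the gauge of $(Y,d)$, with measure $\mu$ and diameter function $\diam'$. If $y\in E\subset Y$ and $\diam E\le Ar$, then
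\begin{equation}\label{eq:qs}
(\diam' E)^p\le C(A)\,\mu(B(y,r)).
\end{equation}
Indeed, by quasisymmetry the $d$-ball $B(y,r)$ contains a $d'$-ball of radius comparable to $\diam'E$.

\subsection{Combinatorial modulus}
Let $Z$ be the boundary of a one-ended hyperbolic group. We give it a visual metric $d\asymp a^{-(\cdot|\cdot)}$, where $a>1$, normalized so that $\diam Z=4$. This space is connected, locally connected, doubling and approximately self-similar \cite{BM,Sw,BourK}. A \emph{curve} is the image of a path. Thus $Z$ is a curve, and so is any connected finite union of curves.

An \emph{approximation} is a sequence of finite covers $\{O_v\}_{v\in W_n}$ of $Z$, $n\geq0$, such that $\diam O_v\le Ca^{-n}$ and every ball of radius $a^{-n}$ meets at most $C$ of the sets $O_v$. These sets are the \emph{cells of level $n$}. For a weight $\rho:W_n\to[0,\infty)$ and a family $\cF$ of curves, put
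\[
L_\rho(\gamma)=\sum_{O_v\cap\gamma\ne\emptyset}\rho(v),\qquad
\Mod_p(\cF,n)=\inf_\rho\sum_{v\in W_n}\rho(v)^p .
\]
The infimum is over \emph{admissible} weights, those with $L_\rho\ge1$ on $\cF$. Modulus is monotone and subadditive in $\cF$, and for $p>1$ the optimal weight is unique.

\begin{lemma}\label{lem:transfer}
Let $\phi_1,\dots,\phi_m$ be maps from subsets $Z_1,\dots,Z_m$ of $Z$ into $Z$ which multiply distances by $a^{-k}$, up to a factor $A$. Suppose that for each $\gamma\in\cF$ the set $\bigcup_i\phi_i(\gamma\cap Z_i)$ contains a member of $\cF'$. Then
\[
\Mod_p(\cF,n)\le C\Mod_p(\cF',n+k),
\]
where $C$ depends only on $A$, $m$, $p$ and the approximations used.
\end{lemma}

\begin{proof}
Let $\rho'$ be admissible for $\cF'$. Let $\rho(v)$ be the sum of $\rho'(w)$ over the cells $O_w$ that meet $\bigcup_i\phi_i(O_v\cap Z_i)$. Then $\rho$ is admissible for $\cF$. Each sum has boundedly many terms, and each $w$ occurs in boundedly many sums.
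\end{proof}

In particular, changing the approximation, or changing the level by a bounded amount, alters modulus by a bounded factor.

Suppose that $Q=\dAR Z>1$. Let $\cF_\delta$ be the family of curves of diameter at least $\delta$. Fix a small $\delta_0>0$ and write
\[
\cM_n=\Mod_Q(\cF_{\delta_0},n),\qquad \cM_n^*=\max_{j\le n}\cM_j .
\]
The next proposition collects known facts from \cite[Section 3]{BourK} and \cite{Car}.

\begin{proposition}\label{prop:basic}
If $\delta_0$ is small enough, the following hold.
\begin{enumerate}
\item For $0<\delta\le\delta_0$, the modulus $\Mod_p(\cF_\delta,n)$ tends to $0$ as $n\to\infty$ if $p>Q$, and does not if $1\le p<Q$.
\item For $A\ge1$, the curves that meet $B(z,Aa^{-k})$ and have diameter at least $a^{-k}/A$ have $Q$-modulus at most $C(A)\cM_n$ at level $k+n$. The weight can be supported on cells that meet $B(z,3Aa^{-k})$.
\item If $\cF\subset\cF_{a^{-k}}$, then $\Mod_Q(\cF,k+n)\le C\Mod_Q(\cF,k)\,\cM_n$.
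\item $\inf_n\cM_n>0$ and $\cM_n^{1/n}\to1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the theorem of Keith--Kleiner and Carrasco Piaggio \cite[Corollary 1.4]{Car}. In (2), each curve has a subcurve in one of boundedly many small balls, and the scaling map of that ball sends the subcurve into $\cF_{\delta_0}$. Lemma \ref{lem:transfer} then applies. For (3), let $\rho$ be admissible at level $k$, and let $\rho_v$ be the weight from (2) for the curves that meet $O_v$. Then $\sum_v\rho(v)\rho_v$ is admissible, and the supports of the $\rho_v$ have bounded overlap.

The same argument gives (3) for exponents $p\in[1,Q]$, with a uniform constant. If $\inf\cM_n=0$, then $C\Mod_p(\cF_{\delta_0},n)<1$ for some large $n$ and some $p<Q$. Iterating (3) contradicts (1). Finally, for $p>Q$, H\"older's inequality gives $\cM_n\le\Mod_p(\cF_{\delta_0},n)^{Q/p}|W_n|^{1-Q/p}$. Since $|W_n|$ grows at most exponentially, letting $p\downarrow Q$ gives the last claim.
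\end{proof}

\subsection{Combinatorial Loewner property}
We use the definition of \cite{BourK} in the corrected form of \cite{Clais,AEB}. Let $\cF(E,F)$ be the family of curves that meet both $E$ and $F$, and let $\Delta(E,F)=\dist(E,F)/\min\{\diam E,\diam F\}$.

\begin{definition}
The space $Z$ satisfies the \emph{CLP} with exponent $Q>1$ if there are positive increasing functions $\phi,\psi$, with $\psi(0+)=0$, such that the following hold.
\begin{itemize}
\item[(CLP1)] $\Mod_Q(\cF(E,F),n)\ge\phi(\Delta(E,F)^{-1})$ for all disjoint continua $E,F$ of diameter at least $a^{-n}$.
\item[(CLP2)] $\Mod_Q(\cF(\overline{B(x,r)},Z\setminus B(x,Ar)),n)\le\psi(1/A)$ for all $r\ge a^{-n}$ and $A>1$.
\end{itemize}
\end{definition}

\subsection{Proof of counterexamples}
The boundary of a graph product is separated by the limit sets of walls. The symmetry in Figure \ref{fig} gives an automorphism of the Cayley graph which fixes a wall of type $s$. We use it in two ways.
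\begin{enumerate}
\item \textbf{Spreading curves.} A curve that crosses the wall meets its own image. Finitely many images of a typical curve therefore form a curve that passes near every point. This gives the CLP.
\item \textbf{Removing pieces.} The automorphism can be applied on one side of the wall only. Together with the symmetries of the building, it moves the limit set of a certain wall of type $t$ transitively. An invariant potential is constant on this set, so no current flows behind the wall, as in a balanced Wheatstone bridge. This happens at all locations and scales, which prevents attainment.
\end{enumerate}

\section{Graph products}\label{sec:gp}

\subsection{General notation}
Let $\Gamma$ be a finite simple graph with vertex set $S$. We write $\lk(s)$ for the set of neighbors of $s$, and $\st(s)=\lk(s)\cup\{s\}$. A graph is \emph{$\kappa$-large} if it has no induced cycle of length $m$ with $4\le m<\kappa$. We always assume that $\Gamma$ is $5$-large.

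Let $q\ge2$, and let $G_s$, $s\in S$, be copies of one group of order $q+1$. The \emph{graph product} $G=G(\Gamma,q)$ is the quotient of their free product in which $G_s$ and $G_t$ commute whenever $s$ and $t$ are adjacent. For $I\subset S$, let $G_I$ be generated by the $G_s$ with $s\in I$. It is the graph product over the induced subgraph on $I$.

Nontrivial elements of $G_s$ are \emph{letters of type $s$}. Let $X$ be the Cayley graph of $G$ with respect to all letters, let $|g|$ be the word length, and let $W_n=\{g:|g|=n\}$. Whether a word is geodesic depends only on its sequence of types, and two geodesic words for the same element differ by commutations. In particular, $X$ depends only on $\Gamma$ and $q$. It is the chamber graph of a right-angled building.

The group $G$ is hyperbolic \cite{Me}. It is one-ended if $\Gamma$ is connected, is not complete, and has no separating clique \cite{Va}. We write $Z=\partial G$ and $Z_I=\partial G_I\subset Z$. We choose the visual metric so that it is invariant under the stabilizer of $1$ in $\Aut(X)$, by taking a supremum over this group.

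As cells we use the \emph{shadows} $O_g$, $g\in W_n$, where $O_g$ is the set of endpoints of geodesic rays from $1$ through $g$. They are closed and form an approximation.

\subsection{Walls and wings}
The \emph{wall} $J=J(g,s)$ is the set of edges of type $s$ in the coset $N(J)=gG_{\st(s)}$, which is called its \emph{carrier}. We use the following standard facts; see \cite[Sections 2 and 8]{Ge} or \cite{Cap}.
\begin{itemize}
\item[(W1)] Deleting the edges of $J$ leaves $q+1$ convex components, the \emph{wings} of $J$. The \emph{rotation group} $gG_sg^{-1}$ permutes them simply transitively. A path is geodesic if and only if it has at most one edge in each wall. Automorphisms of $X$ permute the walls.
\item[(W2)] Two distinct walls \emph{cross} if they contain adjacent sides of an induced square. Their types are then adjacent. If they do not cross, the carrier of each lies in one wing of the other. The walls $J(g,s)$ and $J(g,t)$ cross if and only if $s$ and $t$ are adjacent.
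\item[(W3)] Each coset $gG_I$ is convex. It has a unique point nearest to $1$, its \emph{gate}, and each of its points is joined to $1$ by a geodesic through the gate. Finitely many pairwise intersecting cosets have a common point. Two disjoint cosets lie in different wings of some wall.
\end{itemize}

A wing is \emph{outer} if it does not contain $1$. By (W2), two outer wings of walls that do not cross are nested or disjoint. For a letter $\alpha$ of type $s$, let $H_\alpha$ be the wing of $J(1,s)$ that contains $\alpha$. If $J$ has type $s$ and $g$ is the gate of $N(J)$, then the outer wings of $J$ are the sets $H=gH_\alpha$, and
\begin{equation}\label{eq:add}
|gx|=|g|+|x|\qquad\text{for }x\in H_\alpha .
\end{equation}
We call $|g|$ the \emph{level} of $H$. The point $g\alpha$ is the unique point of $H$ nearest to $1$, and we call it the \emph{root}.

Let $\partial H$ and $\partial J$ be the limit sets of $H$ and $N(J)$. The \emph{open wing} $H^\circ$ is the set of $\xi\in Z$ such that every sequence of vertices converging to $\xi$ is eventually in $H$. A geodesic between different wings meets $N(J)$. Hence $Z\setminus\partial J$ is the disjoint union of the open sets $H^\circ$, and $\partial H=H^\circ\cup\partial J$. By \eqref{eq:add}, an outer wing $H=gH_\alpha$ has $\partial H\subset O_g$, and $g:\partial H_\alpha\to\partial H$ multiplies distances by $a^{-|g|}$ up to a uniform factor.

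\begin{lemma}\label{lem:wings}
There is an integer $R$ with the following properties.
\begin{enumerate}
\item For $z\in Z$ and $k\ge R$, some outer wing $H$ with level in $[k-R,k]$ satisfies $B(z,5a^{-k})\subset H^\circ$.
\item If $H$ is an outer wing of level $k$ and $H^\circ\neq\emptyset$, then $H^\circ$ contains a ball of radius $a^{-k-R}$.
\item Let $\xi\ne\zeta$, and fix a geodesic ray from $1$ to $\xi$. For all but finitely many walls met by the edges of this ray, $\xi$ lies in an outer open wing and $\zeta$ lies in a different open wing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(g_i)$ be a geodesic ray from $1$ to $z$. By hyperbolicity there is a constant $C_1$ as follows. Geodesics from $1$ with a common endpoint stay $C_1$-close. Also, if $y\in B(z,5a^{-k})$, then geodesics from $1$ to vertices near $y$ pass within $C_1$ of $g_k$. A geodesic from $1$ never leaves an outer wing. So if $g_k$ lies in an outer wing $H$ of $J$, then
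\begin{equation}\label{eq:deep}
\dist(g_k,N(J))>C_1\quad\Longrightarrow\quad B(z,5a^{-k})\subset H^\circ .
\end{equation}
Let $C_2$ bound the number of walls whose carriers meet a given ball of radius $C_1$.

(1) Take $R>2C_2$. One of the $R$ walls met between $g_{k-R}$ and $g_k$ has its carrier at distance more than $C_1$ from both of these points. Its gate has length less than $k$. The gate also has length more than $k-R$, since otherwise a geodesic from $1$ through the gate would pass near $g_{k-R}$ inside the carrier. Now apply \eqref{eq:deep}.

(2) For each of the finitely many $\alpha$ with $H_\alpha^\circ\ne\emptyset$, fix a ray from $1$ to a point of $H_\alpha^\circ$, and a vertex on it that lies in $H_\alpha$ at distance more than $C_1$ from the carrier. Translate by $g$, use \eqref{eq:add} and \eqref{eq:deep}, and enlarge $R$.

(3) If $\xi\in\partial J$, then $N(J)$ comes within $C_1$ of every late vertex of the ray. So at most $C_2$ walls have $\xi\in\partial J$. Moreover, the gates $g$ of the walls along the ray tend to infinity, and $\xi\in O_g$. Hence eventually $\zeta\notin O_g$, and $\zeta$ is not in the limit set of any outer wing.
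\end{proof}

\subsection{Symmetries}
The group $\widehat G=G\rtimes\Aut(\Gamma)$ acts on $X$, and it acts on $Z$ by bi-Lipschitz maps. Let $A_s\le\Aut(\Gamma)$ be the pointwise stabilizer of $\st(s)$. For $J=J(g,s)$, put
\[
P_J=g(G_s\times A_s)g^{-1}\le\widehat G .
\]
This group depends only on $J$, and $P_{fJ}=fP_Jf^{-1}$ for $f\in\widehat G$. It moves the points of $N(J)$ by at most $1$, so it fixes $\partial J$ pointwise.

We also need two kinds of automorphisms of $X$ that act on some wings only.
\begin{itemize}
\item For $\sigma\in A_s$, the map $g\sigma g^{-1}$ fixes $N(J)$ pointwise. Applying it on one wing of $J$, and the identity elsewhere, gives a \emph{twist}.
\item Let a rotation $r$ carry a wing $H$ of $J$ to another wing $H'$. Applying $r$ on $H$, $r^{-1}$ on $H'$, and the identity elsewhere gives a \emph{swap}. It preserves types of edges. It is an automorphism because $r$ preserves each clique $xG_s$ with $x\in N(J)$.
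\end{itemize}
A swap of two outer wings fixes $1$. Suitable such swaps replace any one letter of a geodesic word by any other letter of the same type. Hence each orbit in $W_n$ of the stabilizer of $1$ has at least $q^n$ points.

\begin{definition}
A set $I\subset S$ is \emph{closed} if $\sigma(I)=I$ for all $s\in I$ and $\sigma\in A_s$. A vertex $t$ is \emph{removable} if $\lk(t)$ consists of two non-adjacent vertices $t_1,t_2$, and for some $s\in S$ there is a $\sigma\in A_s$ which fixes $t$ and interchanges $t_1$ and $t_2$.
\end{definition}

\subsection{Examples}

\begin{example}\label{ex:K4}
The graph $\Gamma_\ell$ has girth $6\ell$ and no separating clique. Let $x,y,z,w$ be the vertices of the underlying complete graph. The transposition $(zw)$ lies in $A_s$ for the midpoint $s$ of $xy$. So the midpoint of $zw$ is removable.

Suppose that a closed set $I$ contains a cycle. After relabeling, the cycle runs through $xy,yz,zx$ or through $xy,yz,zw$. Then $I$ is invariant under $(zw),(xw),(yw)$, or under $(zw),(xw),(xy)$. Either triple generates the symmetric group, so $I=S$. Thus every proper closed set induces a forest.
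\end{example}

For higher dimensions we use the following theorem of Januszkiewicz and \'Swi\k{a}tkowski \cite[Section 19]{JS}. For all $n$ and $\kappa$ there is a finite, connected, closed, orientable $n$-dimensional pseudomanifold which is a flag complex and whose $1$-skeleton is $\kappa$-large.

\begin{proposition}\label{prop:graphs}
Let $n\ge2$ and $\kappa\ge20$, and let $L$ be the $1$-skeleton of such a pseudomanifold. There is a finite connected $5$-large graph $\Gamma$ with the following properties.
\begin{enumerate}
\item $\Gamma$ contains $L$ and a cycle of length $14$ as induced subgraphs, and its cliques have at most $n+1$ vertices.
\item $\Gamma$ has a removable vertex and no separating clique.
\item Every proper closed set induces a $\kappa$-large subgraph.
\end{enumerate}
\end{proposition}

\begin{proof}
Tile the hyperbolic plane by regular heptagons, three at each vertex. Let $\Theta$ be the symmetry group of the tiling. Let $\cT$ be its $1$-skeleton with every edge subdivided once, and fix a trivalent vertex $x_0$. Let $\mathbb F$ be the free group on generators $y_v$ indexed by the vertices of $L$, and put $\Pi=\Theta*\mathbb F$.

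Start with the $\Pi$-graph $\Pi\times_\Theta\cT$, which consists of one copy $\pi\cT$ of $\cT$ for each coset $\pi\Theta$. For each $\pi\in\Pi$, attach a copy of $L$ by identifying its vertex $v$ with $\pi y_vx_0$. Call the result $\widetilde\Gamma$. It is locally finite, and $\Pi$ acts on it with finite stabilizers and finitely many orbits.

A closed chain of attachments without backtracking would give a relation $\prod_i y_{v_i}\theta_iy_{w_i}^{-1}=1$, in which $w_i\ne v_{i+1}$, and $\theta_i\ne1$ whenever $v_i=w_i$. The normal form in a free product excludes this. Hence every cycle of $\widetilde\Gamma$ lies in a single copy of $\cT$ or of $L$.

Only finitely many conjugacy classes in $\Pi$ contain an element that moves some vertex by at most $2\kappa+2+\diam L$. Let $u_1,\dots,u_m$ represent the nontrivial ones. Any two nontrivial normal subgroups of $\Pi$ intersect nontrivially, so some $u\ne1$ lies in the normal closure of every $u_i$. The group $\Theta$ is non-elementary hyperbolic and has no nontrivial finite normal subgroup. By Hull and Osin \cite[Corollary 1.7 and Section 5]{HO}, such a group has no mixed identities. This means that some retraction $\Pi\to\Theta$ does not kill $u$, and hence it kills no $u_i$. Since $\Theta$ is residually finite, we obtain a normal subgroup $\Pi_0\le\Pi$ of finite index which contains no $u_i$ and satisfies $\Pi=\Pi_0\Theta$.

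Put $\Gamma=\Pi_0\backslash\widetilde\Gamma$. Then $\Theta$ acts on $\Gamma$, and $\cT$ maps onto the vertices of $\Gamma$. Balls of radius $\kappa$ and copies of $L$ map isomorphically onto induced subgraphs. This gives (1).

Let an induced cycle of $\Gamma$ have length in $[4,\kappa)$. It lifts to an induced cycle of $\widetilde\Gamma$, which cannot lie in a copy of $L$. After translating by $\Pi_0$, the lift lies in $\cT$. In particular, $\Gamma$ is $5$-large. The lift contains three consecutive edges $e_1,e_2,e_3$ of the tiling. Nothing was attached at midpoints, so the reflection in the line through $e_i$ induces an element of $A_{s_i}$, where $s_i$ is the image of the midpoint of $e_i$. These three reflections generate the stabilizers of both ends of $e_2$, and hence a group that is transitive on the edges of the tiling. So a closed set containing the cycle is all of $S$. This is (3).

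The line through an edge of the tiling continues through the center of a heptagon and bisects the opposite edge at a right angle. The reflection in this line shows that midpoints are removable. Finally, the preimage in $\cT$ of a clique of $\Gamma$ is a union of vertices and edges of $\cT$ at mutual distance more than $\kappa$. Each of them can be bypassed along the adjacent heptagons. So the complement of the preimage is connected, and the clique does not separate $\Gamma$.
\end{proof}

\section{Conformal dimension of graph products}\label{sec:dim}

Write $Q(\Gamma,q)=\dAR\partial G(\Gamma,q)$. If $\Gamma$ is a cycle of length $m\ge5$, Bourdon \cite{Bou} showed that the boundary is a Menger curve of conformal dimension $1+\log q/\operatorname{arccosh}\frac{m-2}2$. By monotonicity, any $\Gamma$ with an induced cycle of length $m\geq5$ satisfies
\begin{equation}\label{eq:lower}
Q(\Gamma,q)\ge1+\frac{\log q}{\log(m-2)} .
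\end{equation}
We now prove an upper bound. The last step of the proof is the chain criterion of Bonk and Foertsch \cite{BF}.

\begin{proposition}\label{prop:upper}
Let $\Gamma$ be $\kappa$-large, with $\kappa\ge7$, and put $\beta=(\kappa-3)/3$. Suppose that $\Gamma$ has $c\ge1$ nonempty cliques, each with at most $\omega$ vertices. Then
\[
Q(\Gamma,q)\le\frac{\log(cq^\omega)}{\log\beta}.
\]
\end{proposition}

\begin{proof}
We may assume that $G$ is non-elementary. Let $\cC$ be the graph whose vertices are the walls, with an edge between two walls when they cross.

\emph{Step 1: $\cC$ is $\kappa$-large.} Suppose not. Among the induced cycles with length in $[4,\kappa)$, take one that minimizes the number of walls separating two of its carriers. If this number is zero, the carriers have a common vertex by (W3). The types then form an induced cycle in $\Gamma$, which is impossible.

So two members $J_1,J_2$ of the cycle have their carriers in different wings $H_1,H_2$ of a wall $J$. Walk along the cycle from $J_1$, in each direction, up to the first wall whose carrier is not contained in $H_1$. By (W2) the two walls found cross $J$, so they differ from $J_2$. The arc between them through $J_1$ forms, with $J$, an induced cycle with length in $[4,\kappa)$.

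Suppose that a wall $J'$ separates $N(J)$ from a carrier $N(J_3)$ on this arc. Then $N(J_3)\subset H_1$, so $J'$ has an edge in $H_1$, and $N(J')\subset H_1$. Hence $J'$ separates $N(J_3)$ from $N(J_2)$. So every wall counted for the new cycle was counted for the old one, while $J$ is no longer counted. This contradicts minimality.

\emph{Step 2: contraction.} Write $J'<J$ if $N(J)$ lies in an outer wing of $J'$. The \emph{depth} of $J$ is the largest number of walls in an increasing chain that ends at $J$. Let $\cC_j$ be the subgraph of $\cC$ induced on the walls of depth $j$, and let $d_j$ be its path metric. If $J$ has depth $j\ge2$, a \emph{parent} of $J$ is a wall $J'<J$ of depth $j-1$.

Two walls of equal depth that separate a common vertex from $1$ are equal or cross. If two walls cross, some vertex is separated from $1$ by both. Hence parents of equal or crossing walls of depth $j$ are equal or cross.

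Let $J_0,\dots,J_m$ be a geodesic in $\cC_j$ with $m\le\kappa-3$. Every parent $J'$ of any $J_i$ is a parent of $J_0$ or of $J_m$. Otherwise, take the maximal interval of indices around $i$ on which $J'<J_l$. The two walls just outside this interval cross $J'$, and we get an induced cycle with length in $[4,m+2]$, against Step 1. Choose a parent for each $J_i$. At some place along the path, a parent of $J_0$ equals or crosses a parent of $J_m$. So any parents of $J_0$ and $J_m$ are at distance at most $3$. Cutting a longer geodesic into pieces gives
\begin{equation}\label{eq:contract}
d_{j-1}(J_1',J_2')\le\beta^{-1}d_j(J_1,J_2)+3
\end{equation}
whenever $J_1',J_2'$ are parents of walls $J_1,J_2$ of depth $j$.

\emph{Step 3: visual metrics.} Let $T$ be the set of nontrivial elements of the groups $G_I$, with $I$ a clique. Then $|T|\le cq^\omega$. In the rest of the proof, norms $\|x\|$ and Gromov products refer to the generating set $T$. The norm $\|x\|$ is the largest depth of a wall that separates $x$ from $1$. Indeed, one generator meets at most one wall of a chain, and conversely the letters of a geodesic word can be grouped by depth. We claim that all $x_0,\dots,x_m\in G$ satisfy
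\begin{equation}\label{eq:chain}
(x_0|x_m)\ge\min_i(x_{i-1}|x_i)-\log_\beta m-C .
\end{equation}
Let $j_0$ be the integer part of the minimum, and let $x_i'$ be a point of norm $j_0$ on a $T$-geodesic from $1$ to $x_i$. Consecutive points $x_i'$ are at bounded distance. So $x_0'$ and $x_m'$ are joined in $X$ by a path of length at most $Cm$, on which the norm is at least some integer $j\ge j_0-C$. We may assume that $j>\lceil\log_\beta m\rceil$, since otherwise \eqref{eq:chain} is trivial.

For each vertex of this path, choose a wall of depth $j$ that separates it from $1$. For adjacent vertices the sets of separating walls are nested, so consecutive choices are equal or cross. Now apply \eqref{eq:contract} $\lceil\log_\beta m\rceil$ times. We get a path of bounded length in $\cC_{j'}$, where $j'=j-\lceil\log_\beta m\rceil$, whose ends separate $x_0'$ and $x_m'$, respectively, from $1$.

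If one wall of depth $j'$ separates both $x$ and $y$ from $1$, then the norm is at least $j'$ along every $X$-geodesic from $x$ to $y$. Such a geodesic is a quasigeodesic for $T$, so $(x|y)\ge j'-C$. A bounded number of applications of the hyperbolic inequality now gives \eqref{eq:chain}.

Put $\varrho=\beta^{-(\cdot|\cdot)}$ on $\partial G$. By \eqref{eq:chain}, $\varrho(\xi_0,\xi_m)\le Cm\max_i\varrho(\xi_{i-1},\xi_i)$ for every chain. Fix $\theta\in(0,1)$ and an integer $N\ge2$ with $(2CN)^\theta\le N$. We show by induction on $m$ that
\[
\varrho(\xi_0,\xi_m)^\theta\le N\Sigma,\qquad\text{where }\Sigma=\sum_i\varrho(\xi_{i-1},\xi_i)^\theta .
\]
Cut the chain greedily into at most $2N$ pieces, each of which is a single step or has sum at most $\Sigma/N$. By induction, the ends of each piece satisfy $\varrho^\theta\le\Sigma$. Hence $\varrho(\xi_0,\xi_m)^\theta\le(2CN)^\theta\Sigma\le N\Sigma$.

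The infimum of $\Sigma$ over chains is therefore a visual metric with parameter $\beta^\theta$. By Coornaert's theorem \cite{Co}, it is Ahlfors regular of dimension at most $\log|T|/(\theta\log\beta)$. Let $\theta\to1$.
\end{proof}

The next estimate is needed only for the density statement in Theorem \ref{thm:explicit}.

\begin{proposition}\label{prop:double}
Suppose that $G$ is one-ended and $\Gamma$ has an induced cycle of length at least $5$. Then $Q(\Gamma,2q)\le(1+\log2/\log q)\,Q(\Gamma,q)$.
\end{proposition}

\begin{proof}
Use primes for objects associated with $2q$. For each type, choose a two-to-one map from the $2q$ letters of $G'$ onto the $q$ letters of $G$. Applying these maps to geodesic words gives a $1$-Lipschitz map $\pi:G'\to G$, which is $2^n$-to-one from $W_n'$ onto $W_n$. It extends continuously to the boundaries, and $\pi(O'_g)\subset O_{\pi g}$.

This extension is not constant on any non-degenerate continuum. Indeed, by Lemma \ref{lem:wings}(3), the continuum contains a point $x$ in an outer open wing of some wall $J$, and hence also a point $y\in\partial J$. Let $s$ be the type of $J$, and take rays to $x$ and $y$ through the gate $g$. The distance from a word to $G_{\st(s)}$ depends only on its types. So the image of the ray to $y$ stays in $\pi(g)G_{\st(s)}$ after $\pi(g)$, while the image of the ray to $x$ leaves every neighborhood of this coset. By compactness, $\pi$ maps $\cF'_{\delta_0'}$ into $\cF_\delta$ for some $\delta\in(0,\delta_0]$.

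Let $p>Q(\Gamma,q)$, and let $\rho$ be optimal for $\Mod_p(\cF_\delta,n)$. For large $n$ we have $\sum\rho^p\le1$. By uniqueness, $\rho$ is invariant under the stabilizer of $1$, whose orbits have at least $q^n$ points. Thus $\rho\le q^{-n/p}$. The weight $\rho'(g)=\sum\{\rho(h):O_h\cap O_{\pi g}\ne\emptyset\}$ is admissible for $\cF'_{\delta_0'}$. For $p'=(1+\log2/\log q)p$ we get
\[
\sum(\rho')^{p'}\le C2^n\sum\rho^{p'}\le C2^nq^{-n(p'-p)/p}\sum\rho^p=C\sum\rho^p\longrightarrow0 .
\]
So $Q(\Gamma,2q)\le p'$, by Proposition \ref{prop:basic}(1).
\end{proof}

\section{Combinatorial Loewner property}\label{sec:clp}

Throughout this section we work under the following assumption.

\begin{assumption}\label{ass}
The group $G$ is one-ended, $Q=\dAR Z>1$, and $\dAR Z_I<Q$ for every closed set $I\ne S$.
\end{assumption}

\begin{theorem}\label{thm:clp}
Under Assumption \ref{ass}, the space $Z$ satisfies the CLP with exponent $Q$.
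\end{theorem}

We write $\Mod=\Mod_Q$. The sets $gZ_I$, with $g\in G$ and $I\ne S$ closed, are called \emph{exceptional}. There are countably many of them. A point is \emph{generic} if it lies in none of them. Let $\cD_\tau$ be the family of curves that meet every ball of radius $\tau$. Neighborhoods of continua refer to the Hausdorff distance.

\begin{lemma}\label{lem:spread}
Let $\eta$ be a non-degenerate continuum that contains a generic point, and let $\tau>0$. There are a finite set $F\subset\widehat G$ and a neighborhood $\mathcal U$ of $\eta$ such that $\bigcup_{f\in F}f\gamma\in\cD_\tau$ for every curve $\gamma\in\mathcal U$.
\end{lemma}

\begin{proof}
Say that a wall \emph{cuts} $\eta$ if $\eta$ meets two of its open wings. Let $\Lambda$ be generated by the groups $P_J$ of all such walls. We first show that $G\subset\Lambda$. For $g\in G$, put
\[
I(g)=\{s\in S:P_{J(g,s)}\subset\Lambda\}.
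\]
Let $s\in I(g)$. For $\sigma\in A_s$, the element $g\sigma g^{-1}\in\Lambda$ maps $J(g,u)$ to $J(g,\sigma u)$ for every $u\in S$. Hence $I(g)$ is closed. For $\alpha\in G_s$, the element $g\alpha g^{-1}\in\Lambda$ maps $J(g,u)$ to $J(g\alpha,u)$. Hence $I(g\alpha)=I(g)$.

Let $\xi\in\eta$ be generic. By Lemma \ref{lem:wings}(3), all edges of a ray to $\xi$ beyond some vertex $g$ lie in walls that cut $\eta$. So the ray continues inside $gG_{I(g)}$, and $\xi\in gZ_{I(g)}$. Thus $I(g)=S$, and $G\subset\Lambda$.

The orbit $G\xi$ is dense. Choose finitely many elements of $G$ that move $\xi$ to a $\tau/2$-dense set. Write each as a product $r_1\cdots r_m$, where $r_i\in P_{J_i}$ and $J_i$ cuts $\eta$. Let $F$ consist of all initial subproducts, including $1$. A curve $\gamma$ close to $\eta$ meets two open wings of each $J_i$, so it meets $\partial J_i$. Since $r_i$ fixes $\partial J_i$, the curves $r_1\cdots r_{i-1}\gamma$ and $r_1\cdots r_i\gamma$ intersect. So $\bigcup_{f\in F}f\gamma$ is connected, and it is $\tau$-dense if $\gamma$ is close enough to $\eta$.
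\end{proof}

\begin{lemma}\label{lem:dense}
For all $\epsilon,\tau>0$ there are $C$ and $n_0$ such that
\[
\cM_n\le\epsilon\cM_n^*+C\Mod(\cD_\tau,n)\qquad\text{for }n\ge n_0 .
\]
\end{lemma}

\begin{proof}
Let $Y$ be exceptional and $\delta>0$. Let $\cB(Y,\delta,k)$ be the family of curves that have a subcurve of diameter at least $\delta$ in the $a^{-k}$-neighborhood of $Y$. We claim that
\begin{equation}\label{eq:negl}
\Mod(\cB(Y,\delta,k),k)\longrightarrow0\qquad\text{as }k\to\infty .
\end{equation}
If $Y$ is finite, the family is eventually empty. Otherwise, take a $p$-regular metric $d'$ in the gauge of $Y$ with $p<Q$. For $v\in W_k$, let $Y_v$ be the set of points of $Y$ within $a^{-k}$ of $O_v$, and put $\rho(v)=\diam'Y_v$. If two cells share a point of the subcurve, the corresponding sets $Y_v$ intersect. Hence, for large $k$, the length $L_\rho$ is bounded below on $\cB(Y,\delta,k)$ by a positive constant independent of $k$. By \eqref{eq:qs} and bounded overlap, $\sum\rho^p\le C$. Since $\max\rho\to0$, this proves \eqref{eq:negl}.

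Enumerate as $(Y_i,\delta_i)$, $i\geq1$, the pairs with $Y_i$ exceptional and $\delta_i\in(0,\delta_0/10)$ rational. By \eqref{eq:negl} and Proposition \ref{prop:basic}(3), we can choose $k_i$ so that $\cB_i=\cB(Y_i,\delta_i,k_i)$ satisfies
\[
\Mod(\cB_i,n)\le2^{-i}\epsilon\cM_n^*\qquad\text{for }n\ge k_i .
\]

Let $\eta$ be a continuum of diameter at least $\delta_0$. If it contains a generic point, then by Lemmas \ref{lem:spread} and \ref{lem:transfer} it has a neighborhood whose curves have modulus at most $C(\eta)\Mod(\cD_\tau,n)$, for all $n$. If not, Baire's theorem gives $z\in\eta$ and $i$ with $\eta\cap B(z,3\delta_i)\subset Y_i$. A curve close to $\eta$ then has a subcurve of diameter at least $\delta_i$ in $\overline{B(z,2\delta_i)}$, and this subcurve is close to $Y_i$. So all curves in some neighborhood of $\eta$ belong to $\cB_i$.

The space of continua of diameter at least $\delta_0$ is compact. Take a finite subcover and use subadditivity.
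\end{proof}

Next we localize. By Lemma \ref{lem:wings}(1), we can fix $D\ge5a^R$ so large that the wing $H$ given there satisfies $\partial H\subset B(z,Da^{-k})$. For $0<\lambda\le1/2$, let $\cD(z,k,\lambda)$ be the family of curves in $B(z,Da^{-k})$ that meet $B(x,\lambda a^{-k})$ for every $x\in B(z,5a^{-k})$. These curves have diameter at least $a^{-k}$. Put
\[
b_n(\lambda)=\inf_{z\in Z,\ k\ge0}\Mod(\cD(z,k,\lambda),k+n).
\]

\begin{lemma}\label{lem:local}
Each $b_n(\lambda)$ is positive. For all $\epsilon$ and $\lambda$ there are $C$ and $n_0$ such that
\[
\cM_n\le\epsilon\cM_n^*+Cb_n(\lambda)\qquad\text{for }n\ge n_0 .
\]
\end{lemma}

\begin{proof}
We find $\tau=\tau(\lambda)$ with $\Mod(\cD_\tau,n)\le Cb_n(\lambda)$ for all $n$. Both claims then follow, the first from $Z\in\cD_\tau$ and the second from Lemma \ref{lem:dense}.

If $k<R$, then $\cD_\tau\subset\cD(z,k,\lambda)$ for small $\tau$, and the levels differ by less than $R$. Let $k\ge R$, and let $H=gH_\alpha$ be the wing from Lemma \ref{lem:wings}(1). Define a folding map $\phi_\alpha:Z\to\partial H_\alpha$ as follows. On the limit set of each wing of the wall of $H_\alpha$, it is the rotation that takes this wing to $H_\alpha$. All rotations fix the limit set of the wall, so $\phi_\alpha$ is a continuous retraction.

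There are finitely many letters $\alpha$, and the maps $\phi_\alpha$ are uniformly continuous. So if $\tau$ is small in terms of $\lambda$, then $g\phi_\alpha(\gamma)\in\cD(z,k,\lambda)$ for every $\gamma\in\cD_\tau$. The map $g\phi_\alpha$ consists of $q+1$ pieces, each of which multiplies distances by $a^{-k}$ up to a uniform factor. Lemma \ref{lem:transfer} completes the proof.
\end{proof}

For a weight $\rho$ and a set $B$, put $\|\rho\|_B=(\sum_{O_v\cap B\ne\emptyset}\rho(v)^Q)^{1/Q}$. By the definition of modulus, for every weight $\rho$ of level $k+n$ there is a $\gamma\in\cD(z,k,\lambda)$ with
\begin{equation}\label{eq:cheap}
L_\rho(\gamma)\le b_n(\lambda)^{-1/Q}\|\rho\|_{B(z,Da^{-k})}.
\end{equation}

Let $c_n$ be the least constant with the following property. Whenever $k\ge0$, the continua $E,F$ meet $B(z,a^{-k})$ and have diameter at least $a^{-k}$, and $\rho$ is a weight of level $k+n$, there is a $\gamma\in\cF(E,F)$ with
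\[
L_\rho(\gamma)\le c_n\|\rho\|_{B(z,Da^{-k})}.
\]
This constant is finite. Indeed, we may take $\gamma=Z$ if $k<R$, and $\gamma=\partial H=g\phi_\alpha(Z)$ otherwise, and these curves meet at most $C(n)$ cells.

The next lemma is a variant of the passage from balls to continua in \cite[Section 2]{BourK}. It needs the estimate for balls at the single level $n$ only.

\begin{lemma}\label{lem:continua}
There are $\lambda\in(0,1/2]$ and $C$ such that $c_n\le Cb_n(\lambda)^{-1/Q}$ for all $n$.
\end{lemma}

\begin{proof}
Fix an integer $N\ge4^Q$. Let $\lambda=a^{-m}$, with $m$ large in terms of $N$ and $D$, and write $b_n=b_n(\lambda)$. Let $n\ge m$, let $E,F,\rho$ be as above, and put $r=a^{-k}$.

Since $E$ is connected, $E\cap B(z,2r)$ contains $N$ points at mutual distance at least $r/(2N)$. The balls of radius $D\lambda r$ about them lie in $B(z,Dr)$, and no cell of level $k+n$ meets two of them. So one of these points, $x$, satisfies
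\[
\|\rho\|_{B(x,D\lambda r)}\le\tfrac14\|\rho\|_{B(z,Dr)}.
\]
Choose $y\in F$ in the same way. Take $\gamma\in\cD(z,k,\lambda)$ satisfying \eqref{eq:cheap}. Both $E$ and $\gamma$ meet $B(x,\lambda r)$ and have diameter at least $\lambda r$. So they are joined by a curve of $\rho$-length at most $\frac14c_{n-m}\|\rho\|_{B(z,Dr)}$. The same holds for $F$ and $\gamma$. The union of the three curves shows that
\[
c_n\le b_n^{-1/Q}+\tfrac12c_{n-m}.
\]
For the finitely many $n<m$ we have $c_n\le Cb_n^{-1/Q}$. Also, Proposition \ref{prop:basic}(3) gives $b_n\le Cb_{n-j}\cM_j$ for $0\le j\le n$. Therefore
\[
c_n\le C\sum_{0\le i\le n/m}2^{-i}b_{n-im}^{-1/Q}\le Cb_n^{-1/Q}\sum_{i\ge0}2^{-i}\cM_{im}^{1/Q}.
\]
The last series converges by Proposition \ref{prop:basic}(4).
\end{proof}

\begin{lemma}\label{lem:bounded}
For the $\lambda$ of Lemma \ref{lem:continua}, we have $\sup_nb_n(\lambda)<\infty$.
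\end{lemma}

\begin{proof}
Let $r=a^{-k}\le\delta_0/10$, and let $\rho$ be optimal for $\cF_{\delta_0/2}$ at level $k+n$. Then $\sum\rho^Q\le C\cM_{k+n}$, by Proposition \ref{prop:basic}(2). Cover $Z$ by the balls $B(z,r/4)$, where $z$ runs through a maximal $r/4$-separated set. Give the ball about $z$ the weight
\[
\tilde\rho(z)=(b_n(\lambda)^{-1/Q}+c_n)\|\rho\|_{B(z,Dr)}.
\]

Let $\gamma\in\cF_{\delta_0}$. There is a chain of distinct balls that meet $\gamma$, with centers $z_1,\dots,z_j$, such that $d(z_i,z_{i+1})<r/2$ and $d(z_1,z_j)\ge\delta_0-r$. Choose $E_i\in\cD(z_i,k,\lambda)$ by \eqref{eq:cheap}. Both $E_i$ and $E_{i+1}$ meet $B(z_i,r)$, so we can join them using the definition of $c_n$. The union of all these curves has diameter at least $\delta_0/2$, and its $\rho$-length is at most $\sum_i\tilde\rho(z_i)$. Hence $\tilde\rho$ is admissible for $\cF_{\delta_0}$.

By bounded overlap and Lemma \ref{lem:continua}, we get $\cM_k\le Cb_n(\lambda)^{-1}\cM_{k+n}$, with $C$ independent of $k$ and $n$. Iterating gives $\cM_{k+jn}\ge(b_n(\lambda)/C)^j\cM_k$. Since $\cM_n$ grows subexponentially, $b_n(\lambda)\le C$ for all $n\ge1$.
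\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clp}]
Lemmas \ref{lem:local} and \ref{lem:bounded} give $\cM_n\le\frac12\cM_n^*+C$ for large $n$. Hence $\sup\cM_n<\infty$. Now apply Lemma \ref{lem:local} with $\epsilon=\frac12\inf\cM_n/\sup\cM_n$. It shows that $\inf_nb_n(\lambda')>0$ for every $\lambda'\in(0,1/2]$. By Lemma \ref{lem:continua}, $\sup c_n<\infty$.

For (CLP1), let $h=\min\{\diam E,\diam F\}\ge a^{-n}$, and suppose that $\Delta(E,F)\le A$. Take $x\in E$ and $y\in F$ realizing $\dist(E,F)$. Let $k\ge0$ be maximal with $5a^{-k}>\max\{h,d(x,y)\}$. There is an $m=m(A)$ such that $\lambda'=a^{-m}\le1/2$ and $a^{-k-m}\le h$. Since $a^{-n}<5a^{-k}$, we can arrange that $n\ge k+m$ by raising $n$ by an amount depending only on $A$.

Given $\rho$, choose a curve in $\cD(x,k,\lambda')$ by \eqref{eq:cheap}. Join it to $E$ near $x$ and to $F$ near $y$, using the definition of $c_{n-k-m}$. The result lies in $\cF(E,F)$ and has $\rho$-length at most $C(A)\|\rho\|_Z$. Thus $\Mod(\cF(E,F),n)\ge C(A)^{-Q}$.

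For (CLP2), Proposition \ref{prop:basic}(2) bounds the modulus by a constant depending only on $A$. If $A\ge4^j$, each curve of the family crosses the $j$ annuli $\{4^ir\le d(x,\cdot)\le2\cdot4^ir\}$, $0\le i<j$. For each annulus, take an admissible weight of bounded mass that is supported on the cells meeting it. These supports have bounded overlap. So the average of the $j$ weights is admissible and has mass at most $Cj^{1-Q}$, which tends to $0$ as $j\to\infty$.
\end{proof}

\section{Proof of Main theorem}\label{sec:main}

\subsection{Removable wings and porosity}
The following theorem is the counterpart for groups of the theorem on removable edges in \cite{AEB}. It does not assume the CLP.

\begin{theorem}\label{thm:nonatt}
Suppose that $G$ is one-ended, $Q=\dAR Z>1$, and $\Gamma$ has a removable vertex. Then $Z$ does not attain its conformal dimension.
\end{theorem}

Let $t,t_1,t_2,s,\sigma$ be as in the definition of a removable vertex. Since $\sigma$ moves $t_1$ and $t_2$, none of $t,t_1,t_2$ lies in $\st(s)$. The complement graph of $\Gamma$ is connected. Otherwise $\Gamma$ would be a join, one factor would be complete by $5$-largeness, and some vertex would be adjacent to all others. That vertex would lie in $\{t,t_1,t_2\}$, and these are not adjacent to $s$.

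Fix an integer $N$. Let $K$ be the compact group of automorphisms of $X$ that fix the ball of radius $N$ about $1$ pointwise and preserve the set of edges of type $t$. Let $\cV$ be the family of outer wings, of level at least $N$, of those walls $J$ of type $t$ for which $\partial J$ lies in one $K$-orbit. Put
\[
Y=Z\setminus\bigcup_{H\in\cV}H^\circ .
\]
This set is closed and $K$-invariant.

\begin{lemma}\label{lem:porous}
The set $Y$ is porous: there is a $c>0$ such that every small ball $B(z,r)$ contains a ball of radius $cr$ disjoint from $Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:wings}(1), a small ball $B(z,r)$ contains $\partial H_0$ for an outer wing $H_0$ of level $j\ge N$, with $a^{-j}\asymp r$. We find $H\in\cV$ inside $H_0$, of level at most $j+|S|$. The limit set of the wall of $H$ is a Cantor set, while $Z$ is connected and rotations permute the wings. So $H^\circ\ne\emptyset$, and Lemma \ref{lem:wings}(2) will finish the proof.

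Suppose that an outer wing has type $u$ and root $h$, and let $v\notin\st(u)$. By (W2), the carrier of $J(h,v)$ lies in this wing and has gate $h$. So the outer wings of $J(h,v)$ lie in the given wing, and their level is larger by one. Following a path in the complement graph, we find an outer wing $H_1\subset H_0$ of type $s$. Let $h$ be its root, and put $J=J(h,t)$. The outer wings of $J$ lie in $H_1$ and have level at most $j+|S|$. It remains to show that $\partial J$ lies in one $K$-orbit.

We have $N(J)=h(G_t\times(G_{t_1}*G_{t_2}))$. So the points of $\partial J$ are the endpoints of the geodesic rays $h\alpha_1\alpha_2\cdots$ whose letters alternate between the types $t_1$ and $t_2$. The twist by $h\sigma h^{-1}$ on $H_1$ belongs to $K$. It interchanges the rays that start with type $t_1$ and those that start with type $t_2$.

The wall through the edge labeled $\alpha_i$ does not cross the wall of $H_1$, since $t_1,t_2\notin\st(s)$. So its outer wings lie in $H_1$, and swaps between them belong to $K$. Such a swap replaces $\alpha_i$ by any other letter of the same type and leaves the other letters unchanged. Thus elements of $K$ make any two of the rays agree for an arbitrarily long time. Since $K$-orbits are closed, $\partial J$ lies in one orbit.
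\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonatt}]
Suppose that $d'$ is a $Q$-regular metric in the gauge of $Z$, with measure $\mu$. Choose $\delta'>0$ so that every curve in $\cF_{\delta_0}$ has $d'$-diameter at least $\delta'$. Choose $N$ so that $\diam'O_g\le\delta'/4$ for all $g\in W_N$, and define $K$, $\cV$ and $Y$ with this $N$. By quasisymmetry, $\mu$ is doubling for $d$. So Lemma \ref{lem:porous} and the Lebesgue density theorem give $\mu(Y)=0$.

Let $d\varphi$ be the Haar probability measure on $K$. For $g\in W_n$, put
\[
\rho_n(g)=\frac2{\delta'}\int_K\diam'(O_{\varphi g})\,d\varphi\qquad\text{if }O_g\cap Y\ne\emptyset,
\]
and put $\rho_n(g)=0$ otherwise. We use Jensen's inequality, the invariance of $Y$, inequality \eqref{eq:qs} and bounded overlap. They give
\[
\sum_{g\in W_n}\rho_n(g)^Q\le C\sum_{O_g\cap Y\ne\emptyset}(\diam'O_g)^Q\le C\mu(\{x:d(x,Y)<a^{-n}\})\longrightarrow0 .
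\]
We show that $\rho_n$ is admissible for $\cF_{\delta_0}$. This gives $\cM_n\to0$, which contradicts Proposition \ref{prop:basic}(4).

Let $\gamma\in\cF_{\delta_0}$, and take $z,z'\in\gamma$ with $d'(z,z')\ge\delta'$. Put $f=d'(z,\cdot)$ and $\bar f(x)=\int_Kf(\varphi x)\,d\varphi$. The function $\bar f$ is continuous and $K$-invariant. So for each $H\in\cV$ it takes a constant value $c_H$ on the limit set of the wall of $H$, which contains the topological boundary of $H^\circ$.

Walls of type $t$ do not cross one another, so the members of $\cV$ are nested or disjoint. Each lies in a maximal member, and the open wings of the maximal members partition $Z\setminus Y$. Define $\tilde f=\bar f$ on $Y$, and $\tilde f=c_H$ on $H^\circ$ for each maximal $H$. Making this change on finitely many $H^\circ$ preserves continuity. The diameters of the sets $\partial H$ tend to zero, so $\tilde f$ is a uniform limit of continuous functions.

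The group $K$ preserves each cell of level $N$, and each $\partial H$ with $H\in\cV$ lies in such a cell. Hence $\tilde f(x)$ is an average of values of $f$ on a cell of level $N$ that contains $x$, and $|\tilde f-f|\le\delta'/4$. So $\tilde f(\gamma)$ is an interval of length at least $\delta'/2$. Apart from the countably many values $c_H$, this interval is contained in $\bar f(\gamma\cap Y)$. Therefore
\[
\frac{\delta'}2\le\sum_{\substack{g\in W_n\\ O_g\cap\gamma\cap Y\ne\emptyset}}\diam\bar f(O_g)\le\frac{\delta'}2L_{\rho_n}(\gamma),
\]
as required.
\end{proof}

\subsection{Proofs of main theorems}
We need one fact about topological dimension. Graph products of finite groups are virtually torsion-free, and $\dim\partial G=\operatorname{vcd}G-1$ by \cite{BM}. If the cliques of $\Gamma$ have at most $n+1$ vertices, then $G$ acts properly on a contractible complex of dimension at most $n+1$, the Davis realization of its building \cite{Da}. Hence $\dim Z\le n$.

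\begin{proof}[Proof of Theorem \ref{thm:explicit}]
By Example \ref{ex:K4}, the group $G$ is hyperbolic and one-ended, and $\Gamma_\ell$ has a removable vertex. By \eqref{eq:lower},
\[
Q(\ell,q)\ge1+\frac{\log q}{\log(6\ell-2)}>1 .
\]
A proper closed set $I$ induces a forest, which is $\kappa$-large for every $\kappa$. So $\dAR Z_I=0$ by Proposition \ref{prop:upper}. Theorems \ref{thm:clp} and \ref{thm:nonatt} now give the CLP and non-attainment.

The space $Z$ is one-dimensional, and the CLP excludes local cut points \cite[Section 2.2]{BourK}. So $Z$ is a Sierpi\'nski carpet or a Menger curve \cite{KK}. It contains the boundary of Bourdon's building, which is not planar. Hence it is a Menger curve.

The graph $\Gamma_\ell$ has fewer than $24\ell$ nonempty cliques. For $\ell\ge2$, Proposition \ref{prop:upper} gives
\[
Q(\ell,q)\le\frac{\log(24\ell q^2)}{\log(2\ell-1)},
\]
which tends to $1$ as $\ell\to\infty$. Let $1<x<y$. Choose $q$ with $1+\log2/\log q<y/x$, and then $\ell$ with $Q(\ell,q)\le x$. By the lower bound, there is a first $j$ with $Q(\ell,2^jq)>x$. By Proposition \ref{prop:double}, $Q(\ell,2^jq)<y$. This proves density.
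\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n=1$, take $\Gamma=\Gamma_1$ and use Theorem \ref{thm:explicit}. For $n\ge2$, let $\Gamma$ be given by Proposition \ref{prop:graphs} with $\kappa=3\cdot13^{n+1}+3$, and let $c$ be its number of cliques. Then $G=G(\Gamma,q)$ is hyperbolic and one-ended. By \eqref{eq:lower} and Proposition \ref{prop:upper},
\[
\dAR Z\ge1+\frac{\log q}{\log12},\qquad
\dAR Z_I\le\frac{\log q}{\log13}+\frac{\log c}{(n+1)\log13}
\]
for every closed $I\ne S$. So Assumption \ref{ass} holds for all large $q$. By Theorems \ref{thm:clp} and \ref{thm:nonatt}, the space $Z$ satisfies the CLP and does not attain its conformal dimension. In particular, it is not quasisymmetric to a Loewner space.

We have seen that $\dim Z\le n$. Choosing one letter of each type embeds the right-angled Coxeter group on $L$ isometrically in $X$. The flag complex of $L$ has nonzero cohomology in degree $n$, so this Coxeter group has virtual cohomological dimension $n+1$ \cite[Section 8.5]{Da}. Its boundary has dimension $n$ and lies in $Z$. Hence $\dim Z=n$.

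Finally, for every $n\ge1$, take the vertex groups to be $(\mathbb Z/2)^j$ with $j$ large, so that $q=2^j-1$. Then $G$ is a right-angled Coxeter group. By \eqref{eq:lower}, the conformal dimension of $\partial G$ tends to infinity with $j$. Since it is a quasi-isometry invariant of $G$, we obtain infinitely many quasi-isometry classes.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AEB} R. Anttila and S. Eriksson-Bique, \emph{On constructions of fractal spaces using replacement and the combinatorial Loewner property}, arXiv:2406.08062.
\bibitem{AEBprod} R. Anttila and S. Eriksson-Bique, \emph{Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension}, arXiv:2604.19600.
\bibitem{AER} R. Anttila, S. Eriksson-Bique and L. Rainio, \emph{Conformal dimension and its attainment on self-similar Laakso-type fractal spaces}, arXiv:2601.14241.
\bibitem{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).
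\bibitem{BF} M. Bonk and T. Foertsch, \emph{Asymptotic upper curvature bounds in coarse geometry}, Math. Z. 253 (2006).
\bibitem{Bou} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).
\bibitem{BourK} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013).
\bibitem{BP} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem{Cap} P.-E. Caprace, \emph{Automorphism groups of right-angled buildings: simplicity and local splittings}, Fund. Math. 224 (2014).
\bibitem{Car} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{CJQ} H. Chen, H. Jiao and H. Qiu, \emph{Non-attainment of the Ahlfors regular conformal dimension of the Sierpi\'nski carpet}, arXiv:2612.23835.
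\bibitem{Clais} A. Clais, \emph{Combinatorial modulus on boundary of right-angled hyperbolic buildings}, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem{DEB} G. C. David and S. Eriksson-Bique, \emph{Analytically one-dimensional planes and the combinatorial Loewner property}, arXiv:2408.17279.
\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{Ge} A. Genevois, \emph{Cubical-like geometry of quasi-median graphs and applications to geometric group theory}, PhD thesis, 2017, arXiv:1712.01618.
\bibitem{HP} F. Haglund and F. Paulin, \emph{Simplicit\'e de groupes d'automorphismes d'espaces \`a courbure n\'egative}, Geom. Topol. Monogr. 1 (1998).
\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.
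\bibitem{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).
\bibitem{HO} M. Hull and D. Osin, \emph{Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J. Math. 216 (2016).
\bibitem{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006).
\bibitem{KK} M. Kapovich and B. Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).
\bibitem{Kl} B. Kleiner, \emph{The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity}, Proceedings of the ICM, Vol. II, 2006.
\bibitem{Me} J. Meier, \emph{When is the graph product of hyperbolic groups hyperbolic?}, Geom. Dedicata 61 (1996).
\bibitem{OAI} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, 2026.
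\bibitem{Sw} G. A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).
\bibitem{Ty} J. T. Tyson, \emph{Quasiconformality and quasisymmetry in metric measure spaces}, Ann. Acad. Sci. Fenn. Math. 23 (1998).
\bibitem{Va} O. Varghese, \emph{On number of ends of graph products of groups}, Comm. Algebra 48 (2020).
\bibitem{WWZ} Q. Wang, Y. Wen and Y. Zhou, \emph{The standard Sierpi\'nski carpet does not attain its Ahlfors regular conformal dimension}, arXiv:2612.40563.
\end{thebibliography}

\end{document}
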